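\documentclass[10pt]{article}
\usepackage{a4wide,amssymb,amsmath}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}

\def\ad{{\rm ad}}
\def\Sp{{\rm Sp}}
\def\GL{{\rm GL}}
\def\Om{\Omega}

\title{The free subalgebra conjecture for Noetherian domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $A$ be a finitely generated left Noetherian domain over an uncountable algebraically closed field. It is proved that either $A$ satisfies a polynomial identity or its quotient division ring contains a free algebra on two generators. This settles the free subalgebra conjecture of Makar-Limanov and Stafford for these division rings, in every characteristic and with no restriction on growth. Over the same fields we solve a problem of Bell, Drensky and Sharifi: the quotient division ring is left algebraic over a subfield only if $A$ is a PI ring. The proofs concern the denominator sets of a polynomial ring over a division ring that already produce its largest left quotient ring. When there are no free subalgebras, every centralizer gives such a set. When the set is commutative, a denominator of the inverse of a generic matrix serves as a reduced norm.

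{\em Key Words: free subalgebra, division ring, Noetherian domain, denominator set, largest left quotient ring, left algebraic extension.}

{\em Mathematics subject classification 2020: 16K40, 16P40, 16U20, 16S10.}

$${\bf Contents}$$
\begin{enumerate}
\item Introduction.
\item Denominator subrings of a division ring.
\item Division rings without free subalgebras.
\item Commutative denominator subrings.
\item Quotient rings of Noetherian algebras.
\end{enumerate}
\end{abstract}

\section{Introduction}

In this paper the free subalgebra conjecture is proved for the quotient division ring of an {\em arbitrary} countably generated Noetherian domain over $\mathbb{C}$, or over any other uncountable algebraically closed field.

All rings have 1. A {\em free subalgebra} is a subalgebra freely generated by two elements. In a division ring this notion does not depend on the central subfield of scalars \cite[Lemma 1]{MM}. An algebra is {\em affine} if it is finitely generated as an algebra, and {\em locally PI} if its affine subalgebras are PI rings. For division algebras, `finitely generated' means finitely generated as a division algebra. An element $b$ of a division ring $D$ is {\em left algebraic} over a division subring $E$ if $\sum e_ib^i=0$ for some $e_i\in E$, not all zero. The ring $D$ is left algebraic over $E$ if all its elements are.

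\medskip

{\bf The free subalgebra conjecture}. Makar-Limanov found a free subalgebra in the first Weyl skew field \cite{ML1}. He and Stafford conjectured independently that a division algebra has a free subalgebra unless it is locally PI; see \cite{ML2}, \cite{BR2} and \cite[Remark 5.20]{BB}. Some hypothesis is needed, since the countable counterexample to the Kurosh problem announced in \cite{OAI} is an affine Noetherian domain over its centre and has no free subalgebra.

The closest earlier work is that of Bell and Rogalski. Over uncountable fields they proved the conjecture for the quotient rings of iterated Ore extensions of PI domains \cite{BR1}. Over uncountable algebraically closed fields they proved it for the quotient rings of affine domains of Gelfand--Kirillov dimension less than 3 \cite{BR2}. For a countably generated Noetherian domain over such a field of characteristic zero, they showed that the quotient ring has a free subalgebra or is left algebraic over each maximal subfield \cite[Theorem 1.2]{BR2}. Bell, Drensky and Sharifi asked whether the quotient division ring of a non-PI affine Noetherian domain over an algebraically closed field can be left algebraic over a subfield \cite[Section 4, Problem 2]{BDS}. They ruled this out when the degrees are bounded. Our main result rules it out over uncountable fields, and proves the conjecture in this setting.

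\begin{itemize}
\item (Theorem \ref{main}) {\em Let $A$ be a countably generated left Noetherian domain over an uncountable algebraically closed field, and let $D$ be its quotient division ring. The following are equivalent.}
\begin{enumerate}
\item {\em $D$ has no free subalgebra.}
\item {\em $D$ is left algebraic over some subfield.}
\item {\em $D$ is locally PI.}
\end{enumerate}
{\em If $A$ is affine, these conditions hold iff $A$ is a PI ring.}
\end{itemize}

Semi-prime algebras and arbitrary uncountable ground fields are treated in Corollaries \ref{semiprime} and \ref{nonclosed}. The Noetherian condition is used only to control subfields, through the following theorem.

\begin{itemize}
\item (Theorem \ref{alt}) {\em Let $D$ be a division ring, finitely generated over its uncountable centre $k$, with no free subalgebra. If one maximal subfield of $D$ is finitely generated over $k$, then $\dim_kD<\infty$. If no subfield has infinite transcendence degree over $k$, then $D$ is algebraic over $k$.}
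\end{itemize}

We do not decide the conjecture for all division rings with uncountable centre. Two cases remain: algebraic division rings, where it is the Kurosh problem over uncountable fields, and division rings with a subfield of infinite transcendence degree.

\medskip

{\bf Denominator subrings}. Bavula \cite{Ba} studies all the regular left denominator sets of a ring $R$ together, as a poset. This poset has a largest element, and the localization there is the {\em largest left quotient ring} $Q_l(R)$. He also singles out the sets that give one and the same localization \cite[Theorem 2.1, Proposition 3.1]{Ba}. We consider polynomial rings $R=D[X]$ over a division ring, and ask how small a denominator set can be while still giving $Q_l(R)$. A division subring $E$ of $D$ is called a {\em denominator subring} if $E[X]\backslash\{0\}$ is such a set for every finite $X$.

Two elementary facts, which have counterparts in \cite{Ba}, let us move down the poset. A localization of a localization is a single localization (Lemma \ref{den}.(2)), and canonically chosen denominators are preserved by automorphisms (Lemma \ref{cent}). The descent has two stages, from $D$ to a centralizer and from a subfield to the centre.

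\begin{itemize}
\item (Theorem \ref{first}) {\em If $D$ has uncountable centre and no free subalgebra, then the centralizer of any finite set of commuting elements is a denominator subring.}
\item (Theorem \ref{second}) {\em Let $D$ be finitely generated over its infinite centre $k$. If a finitely generated field extension of $k$ is a denominator subring of $D$, then $D$ is algebraic over $k$.}
\end{itemize}

The first stage refines \cite[Theorem 1.1]{BR2} and uses the methods of that paper. It removes a hypothesis in characteristic $p$ and gives algebraicity on a prescribed side. The second stage is the main new step.

\medskip

{\bf Notation}:
\begin{itemize}
\item $C_D(a_1,\ldots,a_d)$ is the centralizer of $a_1,\ldots ,a_d$ in $D$, and $\ad_a(b)=[a,b]=ab-ba$;
\item $X$ is a finite set of central indeterminates, and $s,t,\delta,\lambda,\tau$ are single central indeterminates;
\item $D(X)=Q_l(D[X])$ is the quotient division ring of the Noetherian domain $D[X]$, and $D(t)$ is regarded as a subring of $D((t^{-1}))$;
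\item $Y\oplus Z$ is the block diagonal matrix with blocks $Y$ and $Z$.
\end{itemize}

\section{Denominator subrings of a division ring}

This section contains the definition of a denominator subring and three elementary lemmas.

\medskip

{\it Definition}. A division subring $E$ of a division ring $D$ is a {\em denominator subring} if, for every finite $X$, each element of $D(X)$ has the form $p^{-1}u$ with $0\neq p\in E[X]$ and $u\in D[X]$. Equivalently, $S=E[X]\backslash\{0\}$ is a left denominator set of $D[X]$ and $S^{-1}D[X]=Q_l(D[X])$.

\medskip

As with any left Ore set, finitely many fractions then have a common left denominator in $E[X]$. Statements 1 and 2 below are implicit in \cite[Section 3]{BR2}.

\begin{lemma}\label{den}
Let $F\subseteq E\subseteq D$ be division rings.
\begin{enumerate}
\item Suppose that, for every $X$, all elements of $D[X]$ are left algebraic over $E(X)$. Then $E$ is a denominator subring of $D$.
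\item If $F$ is a denominator subring of $E$, and $E$ is one of $D$, then $F$ is one of $D$.
\item Let $E$ be a denominator subring of $D$. For each row $v\in D^n$ and each $Y\in M_n(D)$, the left $E$-space $\sum_{i\geq0}EvY^i$ is finite dimensional. In particular, $D$ is left algebraic over $E$.
\end{enumerate}
\end{lemma}

{\it Proof}. 1. Let $0\neq b\in D[X]$. After clearing denominators on the left and cancelling a power of $b$ on the right, we have $\sum e_ib^i=0$ with $e_i\in E[X]$ and $e_0\neq0$. Then $e_0b^{-1}\in D[X]$, and so $e_0$ is a left denominator of every fraction $b^{-1}u$.

2. Write an element of $D(X)$ as $p^{-1}u$ with $p\in E[X]$, and write $p^{-1}=q^{-1}v$ with $q\in F[X]$, $v\in E[X]$. The element equals $q^{-1}(vu)$.

3. The matrix $t-Y$ has the inverse $\sum_{i\geq0}Y^it^{-i-1}$ over $D((t^{-1}))$, hence is invertible over $D(t)$. Choose $0\neq p=\sum p_it^i\in E[t]$ with $pv(t-Y)^{-1}\in D[t]^n$. The coefficient of $t^{-1}$ gives $\sum p_ivY^i=0$. So the rows $vY^i$ with $i<\deg p$ span the space. $\Box$

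\medskip

The next lemma is a counting argument of the kind introduced by Amitsur \cite{Am}.

\begin{lemma}\label{count}
Let $k$ be an uncountable central subfield of $D$. If $D$ is left algebraic over a subfield $K\supseteq k$, then $K$ is a denominator subring of $D$.
\end{lemma}

{\it Proof}. A left $K$-basis of $D$ is a left $K[X]$-basis of $D[X]$. Suppose that $b\in D[X]$ is not left algebraic over $K(X)$. For each $j$, the matrix of coordinates of $1,b,\ldots,b^j$ has a nonzero minor $\mu_j\in K[X]$ of order $j+1$. Since $k$ is uncountable, we can choose a point $\xi\in k^X$, one coordinate at a time, with $\mu_j(\xi)\neq0$ for all $j$. Then $b(\xi)\in D$ is not left algebraic over $K$, a contradiction. Now apply Lemma \ref{den}.(1). $\Box$

\begin{lemma}\label{cent}
{\rm (cf.\ \cite[Section 2]{BR2})} For $a\in D$, $C_{D(X)}(a)=C_D(a)(X)$.
\end{lemma}

{\it Proof}. We may assume that $a\neq0$ and, by induction, that $X=\{t\}$. Let $q\in D(t)$ commute with $a$. The nonzero left ideal $\{p\in D[t]\,|\,pq\in D[t]\}$ is preserved by conjugation by $a$. Its unique monic generator $p$ is therefore fixed, and so is $pq$. Thus $p,pq\in C_D(a)[t]$. The reverse inclusion is clear. $\Box$

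\section{Division rings without free subalgebras}

In this section we carry out the first stage of the descent (Theorem \ref{first}). The following result allows us to adjoin central indeterminates freely.

\begin{proposition}\label{ext}
{\rm \cite[Proposition 2.1]{BR2}} If a division ring $D$ has uncountable centre and no free subalgebra, then the same is true of $D(t)$.
\end{proposition}

The minimal relation argument in the next proof is a variant of those in \cite{ML1} and \cite{BR1}. Working with three poles makes it independent of the characteristic.

\begin{lemma}\label{poles}
Let $D$ have uncountable centre and no free subalgebra, and let $a,b\in D$. Then $\sum_je_jba^j=0$ for some $e_j\in C_D(a)$, not all zero.
\end{lemma}

{\it Proof}. {\em Step 1: the equation $\delta u-[a,u]=b$ has a solution $u\in D(\delta)$}. Choose distinct central elements $\kappa_0,\kappa_1,\kappa_2$ of $D$. Put $\Delta=D(\delta)$, $a_i=a+\kappa_i\delta$ and $u_i=(t-a_i)^{-1}\in\Delta(t)$. By a {\em word} we mean a non-empty sequence $w=i_1\cdots i_m$ of letters $0,1,2$ in which adjacent letters differ. Words are ordered by length and then lexicographically. Let
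$$x_w=u_{i_1}bu_{i_2}b\cdots bu_{i_m},\qquad h(w)=i_1 .$$
The product $(t-a_{h(w)})x_w$ equals $bx_{i_2\cdots i_m}$ if $m\geq2$, and equals $1$ if $m=1$.

By Proposition \ref{ext}, the elements $u_0bu_1b$ and $u_0bu_2b$ do not generate a free algebra. Distinct monomials in these two elements, multiplied by $u_0$ on the right, give elements $x_w$ with distinct $w$. Hence there is a relation
$$\sum_wd_wx_w\in\Delta[t],\qquad d_w\in\Delta\ \mbox{ not all zero}.$$
Choose one whose largest word $w_0$ is as small as possible, with $d_{w_0}=1$. Let $i=h(w_0)$ and let $m$ be the length of $w_0$. Multiply the relation by $t-a_i$ on the left. In the new relation the coefficient of $x_w$ is
\begin{equation}\label{coef}
d_wa_{h(w)}-a_id_w+\sum_{l\neq h(w)}d_{lw}b .
\end{equation}
It is zero for $w\geq w_0$, hence for all $w$, by minimality.

If $w$ has length $m$ and $h(w)=j\neq i$, then (\ref{coef}) gives $(\kappa_j-\kappa_i)\delta d_w=[a,d_w]$. Comparing degrees in $\delta$, we get $d_w=0$. If $m=1$ this leaves $u_i\in\Delta[t]$, which is false. So $w_0=iw$ for a word $w$ with $h(w)=j\neq i$. For this word, (\ref{coef}) gives
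$$(\kappa_j-\kappa_i)\delta d_w-[a,d_w]+b=0 .$$
It remains to take $u=-d_w$ and to rescale $\delta$.

{\em Step 2}. The map $\delta-\ad_a$ is injective on $D((\delta^{-1}))$, and so $u=\sum_{n\geq0}\ad_a^n(b)\delta^{-n-1}$. Let $p=\sum p_n\delta^n\in D[\delta]$ be monic of least degree such that $pu\in D[\delta]$. Then
$$[a,p]u=[a,pu]-\delta pu+pb\in D[\delta].$$
Since $[a,p]$ has smaller degree than $p$, it is zero, and so all $p_n\in C_D(a)$. The coefficient of $\delta^{-1}$ in $pu$ gives $\sum p_n\ad_a^n(b)=0$. Expanding the commutators, we get $\sum e_jba^j=0$ with $e_j\in C_D(a)$ and $e_{\deg p}=\pm1$. $\Box$

\begin{lemma}\label{rel}
Let $a,b$ be elements of a division ring $D$. Then $b$ is left algebraic over $C_D(a)$ iff there are $r_0,\ldots,r_m\in D$, not all zero, such that
\begin{equation}\label{Rab}
\sum_{j=0}^mr_ja^nb^j=0\quad\mbox{for all } n\geq0 .
\end{equation}
\end{lemma}

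{\it Proof}. $(\Rightarrow)$ Multiply a relation over $C_D(a)$ by $a^n$ on the left.

$(\Leftarrow)$ Take $m$ minimal and $r_m=1$. The elements $[a,r_j]$ also satisfy (\ref{Rab}), and the last of them is zero. So all of them are zero. Now put $n=0$. $\Box$

\begin{theorem}\label{first}
Let $D$ be a division ring with uncountable centre and no free subalgebra. If $a_1,\ldots,a_d\in D$ commute, then $C_D(a_1,\ldots,a_d)$ is a denominator subring of $D$.
\end{theorem}

{\it Proof}. Let $a,b\in D$.

{\em Step 1: $b$ is left algebraic over $C_D(a)$, or $a$ is left algebraic over $C_D(b)$}. Apply Lemma \ref{poles} to the elements $a$ and $(\lambda-b)^{-1}$ of $D(\lambda)$. By Lemma \ref{cent},
$$\sum_je_j(\lambda-b)^{-1}a^j=0$$
for some $e_j=\sum_le_{jl}\lambda^l\in C_D(a)[\lambda]$, not all zero. Put $r_j=\sum_le_{jl}b^l$. If all $r_j$ vanish, then $b$ is left algebraic over $C_D(a)$. Suppose that they do not. Since $e_j-r_j\in D[\lambda](\lambda-b)$, the sum $\sum r_j(\lambda-b)^{-1}a^j$ is a polynomial in $\lambda$. This means that $\sum r_jb^na^j=0$ for all $n\geq0$. By Lemma \ref{rel}, $a$ is left algebraic over $C_D(b)$.

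{\em Step 2: $b$ is left algebraic over $C_D(a)$}. Apply Step 1 in $D(s)$ to
$$\widetilde a=(1-s)a+sb,\qquad \widetilde b=sa+(1-s)b .$$
The automorphism $s\mapsto1-s$ interchanges these elements, so both alternatives hold for them. By Lemma \ref{rel}, $\sum r_j\widetilde a^n\widetilde b^j=0$ for all $n\geq0$ and some $r_j\in D(s)$, not all zero. After a left multiplication we may assume that all $r_j$ lie in $D[s]$ and that not all are divisible by $s$. Put $s=0$ and apply Lemma \ref{rel} again.

{\em Step 3}. Apply Step 2 to $D(X)$. By Lemma \ref{cent}, $D(X)$ is left algebraic over $C_D(a)(X)$. So $C_D(a)$ is a denominator subring, by Lemma \ref{den}.(1).

Finally, let $E_0=D$ and $E_i=C_D(a_1,\ldots,a_i)$. Each $E_i$ has uncountable centre and no free subalgebra. Moreover, $a_{i+1}\in E_i$ and $E_{i+1}=C_{E_i}(a_{i+1})$. The theorem follows from Lemma \ref{den}.(2). $\Box$

\section{Commutative denominator subrings}

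This section is devoted to the second stage of the descent.

\begin{theorem}\label{second}
Let $D$ be a division ring, finitely generated over its infinite centre $k$. Suppose that a subfield $K=k(a_1,\ldots,a_d)$ is a denominator subring of $D$. Then $[K:k]<\infty$ and $D$ is algebraic over $k$.
\end{theorem}

The hypotheses of Theorem \ref{second} are in force until the end of its proof. We construct a simple module $N$ that is a sum of weight spaces for $K$. A substitute for the reduced norm shows that $N$ has only finitely many weights. The symmetric functions of the weights then turn out to be algebraic over $k$.

\medskip

{\bf The module $N$ and its weights}. Fix a maximal subfield $L\supseteq K$ of $D$ and an algebraic closure $\Om$ of $L$. For a $k$-space $V$, write $V_\Om=\Om\otimes_kV$. Let
$$N=\Om\otimes_LD,\qquad v_0=1\otimes1\in N .$$
Then $N$ is a right $D_\Om$-module. We write the scalars from $\Om$ on the left, so that $v_0c=cv_0$ for $c\in L$. Matrices act on the right on the spaces $N^n$ of rows.

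\begin{lemma}\label{simple}
\begin{enumerate}
\item The $D_\Om$-module $N$ is simple.
\item Each $Y\in M_n(D)$ acts locally finitely on the $\Om$-space $N^n$. If $Y$ is invertible, then every $Y$-stable subspace is $Y^{-1}$-stable.
\end{enumerate}
\end{lemma}

{\it Proof}. 1. In a nonzero submodule take a nonzero element $v=\sum_{i=1}^m\omega_i\otimes x_i$ with $m$ minimal. The $\omega_i$ are linearly independent over $L$, and we may assume that $x_1=1$. For $c\in L$, the element $vc-cv=\sum_{i\geq2}\omega_i\otimes[x_i,c]$ is shorter than $v$, hence zero. So all $x_i$ lie in $C_D(L)=L$. Then $v\in\Om v_0$, and $v$ generates $N$.

2. Local finiteness follows from Lemma \ref{den}.(3). An injective locally finite operator is bijective on each stable subspace. $\Box$

\medskip

A {\em character} is a $k$-algebra homomorphism $y:K\to\Om$. We extend it linearly to $K_\Om$ and apply it to matrices entry by entry. The image of a $k$-algebra homomorphism $\rho:K\to M_r(\Om)$ can be put in triangular form. The characters $y_1,\ldots,y_r$ on the diagonal are the {\em weights} of $\rho$, and $\det\rho(c)=\prod y_i(c)$ for $c\in K_\Om$.

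Let $\psi:K\to M_n(D)$ be a $k$-algebra homomorphism. The matrices $\psi(a_i)$ commute. So, by Lemma \ref{simple}.(2), $N^n$ is a union of finite dimensional $\psi(K)$-stable subspaces. It is therefore the direct sum of generalized eigenspaces indexed by the set of characters
$$\Sp(\psi)=\{y\,|\,\mbox{there is } 0\neq w\in N^n\mbox{ with } w\psi(c)=y(c)w\mbox{ for all } c\in K\}.$$
For the inclusion $\iota:K\to D$ we write $\Sp=\Sp(\iota)$ and $N=\bigoplus_{y\in\Sp}N_y$. Such decompositions are familiar from the theory of Harish-Chandra subalgebras \cite{DFO}.

The homomorphism $\psi$ also makes the space of columns $D^n$ into a $(K,D)$-bimodule $B_\psi$. In particular, $B_\iota=D$.

\begin{lemma}\label{disj}
If the bimodule $B_\psi$ is simple and is not isomorphic to $D$, then $\Sp(\psi)\cap\Sp=\emptyset$.
\end{lemma}

{\it Proof}. Let $y\in\Sp(\psi)$, with eigenvector $w$. View $N$ as a $(K,D)$-bimodule, where $K$ acts on the left through $y$. For each $\omega\in\Om$, the map $B_\psi\to N$, $\xi\mapsto\omega w\xi$, is a bimodule homomorphism. The sum of the images is a nonzero $D_\Om$-submodule, hence equals $N$. So the bimodule $N$ is a sum of copies of $B_\psi$. If $y\in\Sp$, it is for the same reason a sum of copies of the simple bimodule $D$. Then $B_\psi\simeq D$. $\Box$

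\medskip

{\bf A substitute for the reduced norm}. The polynomial $f$ below comes from a denominator of the inverse of a generic matrix.

\begin{lemma}\label{norm}
Let $n\geq1$, and let $V\subseteq D$ be a finite dimensional $k$-subspace containing $1$. There are a polynomial function $f:M_n(V_\Om)\to\Om$ and a finite dimensional $K$-stable $\Om$-subspace $W\subseteq N$ such that
\begin{enumerate}
\item $f(0)=0$ and $f(I_n)=1$;
\item if $f(Y)=0$, then $wY=0$ for some $0\neq w\in W^n$;
\item if $Y(\tau)\in\GL_n(D[\tau])$ has all its coefficients in $M_n(V)$, then $f(Y(0))=f(Y(1))$.
\end{enumerate}
\end{lemma}

{\it Proof}. Let $\{e_l\}$ be a basis of $V$, let $X=\{x_{ijl}\}$, and let $G=(\sum_lx_{ijl}e_l)_{i,j}\in M_n(D[X])$. We identify $\Om^X$ with $M_n(V_\Om)$ by $\xi\mapsto G(\xi)$.

The matrix $G$ is invertible over $D(X)$. Otherwise $uG=0$ for a nonzero row $u\in D[X]^n$. Expand this equality at the point of $k^X$ where $G=I_n$. The lowest homogeneous component of $u$ must then vanish, which is absurd.

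Since $K$ is a denominator subring, the first row of $G^{-1}$ is $p^{-1}u$ with $0\neq p\in K[X]$ and $u\in D[X]^n$. In the free $\Om[X]$-module $N[X]^n$ we get
$$(v_0u)G=p\cdot(v_0,0,\ldots,0),$$
where $p$ is now regarded as an element of $\Om[X]$. Write $v_0u=hw$, where $h\in\Om[X]$ and the coordinates of $w$ have no common factor. Then $h$ divides $p$, and
\begin{equation}\label{wG}
wG=f\cdot(v_0,0,\ldots,0),\qquad f=p/h\neq0 .
\end{equation}
Since $G(0)=0$, we have $f(0)=0$.

Choose a finite dimensional $K$-stable subspace $W$ with $w\in W[X]^n$. The set $\Sigma$ of matrices in $M_n(V_\Om)$ that are not injective on $W^n$ is Zariski closed, being defined by the vanishing of minors. Let $\pi$ be an irreducible factor of $f$. It does not divide all the coordinates of $w$, and so $w(\xi)\neq0$ on a dense subset of the hypersurface $\pi=0$. By (\ref{wG}), this subset lies in $\Sigma$. Hence all zeros of $f$ lie in $\Sigma$, which is statement 2. In particular $f(I_n)\neq0$, and we rescale $f$ to get statement 1.

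In statement 3, the matrix $Y(\omega)$ is invertible over $D_\Om$ for every $\omega\in\Om$. By statement 2, the polynomial $f(Y(\tau))\in\Om[\tau]$ has no roots. So it is constant. $\Box$

\begin{proposition}\label{closed}
Let $\varphi:K\to M_r(K)$ be a $k$-algebra homomorphism. There is a finite non-empty set $T\subseteq\Sp$ with the following property: if $z\in T$ and $y\in\Sp$ is a weight of $z\varphi:K\to M_r(\Om)$, then $y\in T$.
\end{proposition}

{\it Proof}. Let $U$ be the $k$-span of $1,a_1,\ldots,a_d$. Distinct characters restrict to non-proportional linear forms on $U_\Om$, since they agree at $1$ and $U$ generates the field $K$. Let $U'\subseteq K$ be the finite dimensional $k$-space spanned by $U$ and the entries of the matrices in $\varphi(U)$. Put $n=2r$.

{\em Step 1: the choice of $f$}. A composition series of the bimodule $B_\varphi$ gives a matrix $g\in\GL_r(D)$ such that $g^{-1}\varphi(c)g$ is block upper triangular for all $c\in K$. Its diagonal blocks are $\psi_1(c),\ldots,\psi_l(c)$, where the bimodules $B_{\psi_j}$ are simple. We choose the bases so that $\psi_j=\iota$ whenever $B_{\psi_j}\simeq D$. Let $\psi=\psi_1\oplus\cdots\oplus\psi_l$.

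By Whitehead's lemma, $g\oplus g^{-1}$ is a product of elementary matrices. Multiplying their off-diagonal entries by $\tau$, we obtain $H(\tau)\in\GL_n(D[\tau])$ with $H(0)=I_n$ and $H(1)=g\oplus g^{-1}$. For $c\in U$, put
$$Y_c(\tau)=H(\tau)^{-1}\bigl(\varphi(c)\oplus I_r\bigr)H(\tau),\qquad
Z_c(\tau)=\bigl((1-\tau)\psi(c)+\tau g^{-1}\varphi(c)g\bigr)\oplus I_r .$$
If $c\neq0$, both matrices lie in $\GL_n(D[\tau])$. For $Z_c$ this holds because it is block triangular with constant invertible diagonal blocks.

The coefficients of $Y_c$ and $Z_c$ are affine functions of $c\in U$. So they all lie in $M_n(V)$ for a single finite dimensional $k$-space $V\supseteq U'$. Take $f$ and $W$ as in Lemma \ref{norm}. Since $Y_c(1)=Z_c(1)$, Lemma \ref{norm}.(3) gives
\begin{equation}\label{inv}
f(\varphi(c)\oplus I_r)=f(\psi(c)\oplus I_r)
\end{equation}
for $0\neq c\in U$. As $k$ is infinite, (\ref{inv}) holds for all $c\in U_\Om$.

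{\em Step 2: the restriction of $f$ to $M_n(U'_\Om)$}. The space $W$ has a complete flag of $K$-stable subspaces. Let $T_0\subseteq\Sp$ be the finite set of characters on its factors. A matrix $Y\in M_n(U'_\Om)$ preserves the induced filtration of $W^n$, and acts on the factors as $z(Y)$ with $z\in T_0$. By Lemma \ref{norm}.(2), $f(Y)=0$ implies that $\det z(Y)=0$ for some $z\in T_0$.

Each polynomial $\det z(Y)$ is irreducible, because the entries of $z(Y)$ are independent linear forms in $Y$. By the Nullstellensatz and Lemma \ref{norm}.(1), there are a non-empty subset $T\subseteq T_0$ and integers $m_z\geq1$ such that
\begin{equation}\label{prod}
f(Y)=\prod_{z\in T}(\det z(Y))^{m_z}\quad\mbox{for all } Y\in M_n(U'_\Om).
\end{equation}
In particular, if $z\in T$ and $y$ is a weight of $z\varphi$, then the linear form $y(c)$ divides the left-hand side of (\ref{inv}).

{\em Step 3: the right-hand side of {\rm (\ref{inv})}}. Let $e$ be the number of blocks $\psi_j$ equal to $\iota$. Let $\Theta$ be the union of the sets $\Sp(\psi_j)$ over the other blocks. By Lemma \ref{disj}, $\Theta\cap\Sp=\emptyset$. For $c,c'\in U_\Om$, define
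$$P(c,c')=f\bigl(\psi_1(c_1)\oplus\cdots\oplus\psi_l(c_l)\oplus I_r\bigr),\qquad
c_j=\begin{cases}c&\text{if }\psi_j=\iota,\\ c'&\text{otherwise.}\end{cases}$$

Suppose that $P(c,c')=0$. By Lemma \ref{norm}.(2), one of the blocks $\psi_j(c_j)$ kills a nonzero row with entries in $W$. All such rows lie in a fixed finite dimensional $\psi_j(K)$-stable space, which involves finitely many characters. So there is a finite set $T_1\subseteq\Theta$, independent of $c$ and $c'$, such that $z(c)=0$ for some $z\in T_0$ or $z'(c')=0$ for some $z'\in T_1$.

Since $P(1,1)=1$, the polynomial $P$ is a product of such linear forms. By (\ref{prod}), $P(c,1)=\prod_{z\in T}z(c)^{em_z}$. Hence the factors of $P$ that involve $c$ belong to $T$. The right-hand side of (\ref{inv}) equals $P(c,c)$, and so it is a product of linear forms from $T\cup\Theta$.

Comparing with Step 2, we see that every weight of $z\varphi$, for $z\in T$, lies in $T\cup\Theta$. If it lies in $\Sp$, then it lies in $T$. $\Box$

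\medskip

{\bf Proof of Theorem \ref{second}}. Let $b_1,\ldots,b_m$ generate the division algebra $D$ over $k$.

{\em Step 1: the set $\Sp$ is finite}. Apply Lemma \ref{den}.(3) to $a_1,\ldots,a_d$ in turn. It shows that $M=\sum_iKb_i\,k[a_1,\ldots,a_d]$ is a finite dimensional left $K$-space (cf.\ \cite[Proposition 3.3]{BR2}). Right multiplication by a nonzero element of $k[a_1,\ldots,a_d]$ is injective on $M$, hence bijective. So $MK=M$. Let $x$ be the column formed by a left $K$-basis $x_1,\ldots,x_r$ of $M$. The rule
$$xc=\varphi(c)x,\qquad c\in K,$$
defines a $k$-algebra homomorphism $\varphi:K\to M_r(K)$. Let $T$ be as in Proposition \ref{closed}, and let $N_T=\bigoplus_{z\in T}N_z$.

Fix $z\in T$. The subspace $(N_z)^r$ is $\varphi(K)$-stable. Filtering the finite dimensional $K$-stable subspaces of $N_z$ as before, we see that the characters of $\varphi(K)$ on $(N_z)^r$ are weights of $z\varphi$. The map $\mu:N^r\to N$, $w\mapsto wx$, satisfies $\mu(w\varphi(c))=\mu(w)c$. Therefore $\mu((N_z)^r)$ is contained in the sum of those $N_y$ for which $y\in\Sp$ is a weight of $z\varphi$. By the choice of $T$, $\mu((N_z)^r)\subseteq N_T$.

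If $b_i=\sum c_jx_j$ with $c_j\in K$, and $v\in N_z$, then $vb_i=\mu(vc_1,\ldots,vc_r)\in N_T$. Thus $N_T$ is stable under all $b_i$. The elements of $D$ that preserve $N_T$ form a division subalgebra, by Lemma \ref{simple}.(2). So $N_T$ is a nonzero submodule of the simple module $N$. Hence $\Sp=T$.

{\em Step 2: a polynomial for $c\in K$}. By Step 1, the set $\Lambda\subseteq\Om$ of eigenvalues of $c$ on $N$ is finite. It contains $c$, because $v_0c=cv_0$. The group ${\rm Aut}(\Om/L)$ acts semilinearly on $N$ and commutes with $D$, so it permutes $\Lambda$. Therefore
$$\chi(t):=\prod_{\alpha\in\Lambda}(t^q-\alpha^q)=\prod_{\alpha\in\Lambda}(t-\alpha)^q\in L[t],$$
where $q=1$ in characteristic zero and $q$ is a suitable power of $p$ in characteristic $p$. The element $c$ is a root of $\chi$. Let $\Gamma\subseteq L$ be the $k$-algebra generated by the coefficients of $\chi$, and write $\chi^j=\sum_i\gamma_{ji}t^i$.

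{\em Step 3: $\ad_\gamma$ is locally nilpotent on $D$ for each $\gamma\in\Gamma$}. Substituting the action of $c$ into $\chi\in\Om[t]$ gives a locally nilpotent operator on $N$. Apply it to $1\otimes b$, where $b\in D$. We find $j$ such that
\begin{equation}\label{nil}
\sum_i\gamma_{ji}\,b\,c^i=0\quad\mbox{in } D.
\end{equation}

The commutative affine algebra $\Gamma\subseteq D$ acts locally finitely on $N$ on the right. Let $v\neq0$ be a common eigenvector, so that $v\gamma=\eta(\gamma)v$ for a homomorphism $\eta:\Gamma\to\Om$. Applying (\ref{nil}) to $v$ gives $\sum_i\eta(\gamma_{ji})(vb)c^i=0$. The vectors $vb$ span $N$, since $N$ is simple. So substituting the action of $c$ into $\eta(\chi)$ also gives a locally nilpotent operator on $N$. Hence each $\alpha\in\Lambda$ is a root of $\eta(\chi)$.

Now $\eta(\chi)$ is a monic polynomial of degree $|\Lambda|$ in $t^q$, and the elements $\alpha^q$ are distinct. So $\eta(\chi)=\chi$, that is, $\eta$ is the inclusion of $\Gamma$ in $\Om$. Consequently, the only eigenvalue of $\gamma\in\Gamma$ on $N$ is $\gamma$ itself. The operator $v\mapsto\gamma v-v\gamma$ is thus locally nilpotent on $N$. Its restriction to $1\otimes D$ is $\ad_\gamma$.

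{\em Step 4: each $\gamma\in\Gamma$ is algebraic over $k$}. In characteristic $p$, the map $\ad_{\gamma^{p^e}}=(\ad_\gamma)^{p^e}$ kills $b_1,\ldots,b_m$ for large $e$, and so $\gamma^{p^e}\in k$.

In characteristic zero, suppose that $\gamma\notin k$. By Step 3, there is $b\in D$ such that $u=[\gamma,b]\neq0$ and $[\gamma,u]=0$. Then $b'=bu^{-1}$ satisfies $[\gamma,b']=1$. By Lemma \ref{den}.(3), there is a monic relation $\sum c_i(b')^i=0$ over $K$. Take one of least degree. Since $\gamma$ commutes with $K$, applying $\ad_\gamma$ gives the shorter relation $\sum ic_i(b')^{i-1}=0$, a contradiction.

By Steps 2 and 4, every $c\in K$ is algebraic over $k$, and so $[K:k]<\infty$. For each $b\in D$, the space $\sum_iKb^i$ is then finite dimensional over $k$. Hence $b$ is algebraic over $k$. $\Box$

\begin{corollary}\label{leftalg}
Let $D$ be finitely generated over its uncountable centre $k$. If $D$ is left algebraic over a maximal subfield $K$ that is finitely generated over $k$, then $\dim_kD<\infty$.
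\end{corollary}

{\it Proof}. By Lemma \ref{count} and Theorem \ref{second}, $[K:k]<\infty$. A division ring with a maximal subfield of finite degree over the centre is finite dimensional over the centre \cite[(15.8)]{Lam}. $\Box$

\section{Quotient rings of Noetherian algebras}

In this section the two stages are combined (Theorem \ref{alt}) and applied to Noetherian algebras. For a semi-prime left Noetherian ring $A$, the ring $Q_l(A)$ is the semi-simple classical left quotient ring of $A$ \cite[Theorem 2.9]{Ba}.

\begin{theorem}\label{alt}
Let $D$ be a division ring, finitely generated over its uncountable centre $k$, with no free subalgebra.
\begin{enumerate}
\item If some maximal subfield of $D$ is finitely generated over $k$, then $\dim_kD<\infty$.
\item If no subfield of $D$ containing $k$ has infinite transcendence degree over $k$, then $D$ is algebraic over $k$.
\end{enumerate}
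\end{theorem}

{\it Proof}. 1. A maximal subfield $K=k(a_1,\ldots,a_d)$ equals $C_D(a_1,\ldots,a_d)$. By Theorem \ref{first} and Lemma \ref{den}.(3), $D$ is left algebraic over $K$. Apply Corollary \ref{leftalg}.

2. By the hypothesis, there is a finite, possibly empty, sequence $a_1,\ldots,a_d$ of commuting elements, algebraically independent over $k$, that cannot be extended. Then $E=C_D(a_1,\ldots,a_d)$ is algebraic over its central subfield $K=k(a_1,\ldots,a_d)$. By Lemma \ref{count}, $K$ is a denominator subring of $E$. By Theorem \ref{first} and Lemma \ref{den}.(2), it is one of $D$. Apply Theorem \ref{second}. $\Box$

\medskip

{\bf Noetherian domains}. We use the following known results on subfields.

\begin{theorem}\label{known}
\begin{enumerate}
\item {\rm \cite[Theorem 1.2]{Be}} Let $A$ be a countably generated left Noetherian algebra over an uncountable algebraically closed field $k$. Then $A\otimes_kF$ is left Noetherian for every field extension $F$ of $k$.
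\item {\rm (\cite{Va}; see the proof of \cite[Corollary 1.3]{Be})} Let $D$ be a division algebra over any field $k$, and let $F\supseteq k$ be a subfield of $D$. If $D\otimes_kF$ is left Noetherian, then $F$ is finitely generated over $k$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{main}
Let $A$ be a countably generated left Noetherian domain over an uncountable algebraically closed field $k$, and let $D=Q_l(A)$. The following are equivalent.
\begin{enumerate}
\item $D$ has no free subalgebra.
\item $D$ is left algebraic over some subfield.
\item $D$ is locally PI.
\end{enumerate}
If $A$ is affine, these conditions hold iff $A$ is a PI ring.
\end{theorem}

{\it Proof}. The ring $D\otimes_kF$ is a left localization of $A\otimes_kF$. So, by Theorem \ref{known}, all subfields of $D$ containing $k$ are finitely generated over $k$.

$(1\Rightarrow2)$ A maximal subfield is the centralizer of a finite set of its generators. Apply Theorem \ref{first} and Lemma \ref{den}.(3).

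$(2\Rightarrow3)$ Enlarging the subfield, we may assume that $D$ is left algebraic over a maximal subfield $K$. Any finite subset of $D$ generates, together with $K$, a finitely generated division $k$-algebra $D'$. The centre of $D'$ contains $k$, hence is uncountable, and $K$ is a maximal subfield of $D'$. By Corollary \ref{leftalg}, $D'$ is finite dimensional over its centre. So it is a PI ring.

$(3\Rightarrow1)$ A free algebra on two generators satisfies no polynomial identity.

If $A$ is affine, then statement 3 implies that $A$ is a PI ring. Conversely, the quotient ring of a PI domain is a PI ring, by Posner's Theorem. $\Box$

\medskip

{\it Remark}. A division ring with uncountable centre that has a free subalgebra also contains the group algebra of a free group of rank 2 \cite{GS}. So $Q_l(A)$ contains this group algebra whenever the conditions of Theorem \ref{main} fail.

\medskip

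{\bf Semi-prime algebras and other ground fields}.

\begin{corollary}\label{semiprime}
Let $A$ be an affine semi-prime left Noetherian algebra over an uncountable algebraically closed field $k$. Then either $A$ is a PI ring or $Q_l(A)$ has a free $k$-subalgebra.
\end{corollary}

{\it Proof}. Write $Q_l(A)=\prod_iM_{n_i}(D_i)$, where the $D_i$ are division algebras. By Theorem \ref{known}.(1), $Q_l(A)\otimes_kF$ is left Noetherian for every field $F\supseteq k$. Hence so are the rings $D_i\otimes_kF$. By Theorem \ref{known}.(2), the subfields of $D_i$ containing $k$ are finitely generated.

Suppose that $Q_l(A)$ has no free subalgebra. Then no $D_i$ has one. Let $D_i'\subseteq D_i$ be the division algebra generated by the matrix entries of a finite set of generators of $A$. By Theorem \ref{alt}.(1), each $D_i'$ is finite dimensional over its centre. So $A\subseteq\prod_iM_{n_i}(D_i')$ is a PI ring. $\Box$

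\begin{corollary}\label{nonclosed}
Let $A$ be an affine left Noetherian domain over any uncountable field $k$. Then either $Q_l(A)$ is algebraic over its centre or it has a free subalgebra.
\end{corollary}

{\it Proof}. By Theorem \ref{alt}.(2), it suffices to exclude an infinite sequence $c_1,c_2,\ldots$ of commuting elements of $Q_l(A)$ that are algebraically independent over $k$. Suppose that such a sequence exists.

Fix a countable $k$-basis of $A$ containing 1, and write each $c_i$ as a left fraction. There is a countable subfield $k_0\subseteq k$ such that the $k_0$-span $A_0$ of the basis is a subring containing all these numerators and denominators. Then $A=A_0\otimes_{k_0}k$. The purely transcendental extension $F=k_0(c_1,c_2,\ldots)$ embeds in $k$ over $k_0$, since $k$ is uncountable. By faithful flatness, $A_0$ and $A_0\otimes_{k_0}F$ are left Noetherian. So $F\subseteq Q_l(A_0)$, and $Q_l(A_0)\otimes_{k_0}F$ is left Noetherian. This contradicts Theorem \ref{known}.(2). $\Box$

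\end{document}
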